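\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Db}{\overline D}
\newcommand{\Ib}{\overline I}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ord}{\mathrm{ord}}
\begin{document}
\title[Pro-$p$ Galois groups of number fields]
{Uchida's conjecture and the Neukirch--Uchida theorem for pro-$p$ Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By the theorem of Neukirch and Uchida \cite{Neu,Uch76}, the absolute Galois group of a number field determines the field. There are two classical ways to ask for more. One is to allow open homomorphisms in place of isomorphisms. The other is to keep only a small quotient of the Galois group, such as its maximal pro-$p$ quotient. This paper makes both changes at once. It also treats totally real fields, which for odd $p$ lie outside the known pro-$p$ theorems.

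Number fields are subfields of $\Qb$ of finite degree, primes are non-archimedean, and homomorphisms of profinite groups are continuous. For a number field $k$ and a prime number $p$, let $G_k$ be the absolute Galois group, $k(p)$ the maximal pro-$p$ extension, and $G_k(p):=\Gal(k(p)/k)$. A field is {\it $p$-closed} if it has no cyclic extension of degree $p$, and {\it solvably closed} if this holds for all $p$. Let $\Omega'/K$ and $\Omega/k$ be Galois extensions of number fields $K$ and $k$. We say that
\[
\sigma:\Gal(\Omega'/K)\longrightarrow\Gal(\Omega/k)
\]
is {\it induced} by a field embedding $j:\Omega\to\Omega'$ if $g\circ j=j\circ\sigma(g)$ for all $g$. Then $j(k)\subseteq K$.

The following was conjectured by Uchida \cite{Uch81} and has recently been proved.

\begin{known}[OpenAI \cite{OAI}]
If $\Omega'$ and $\Omega$ are solvably closed, then every open homomorphism $\Gal(\Omega'/K)\to\Gal(\Omega/k)$ is induced by a unique field embedding.
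\end{known}

The proof uses infinitely many auxiliary primes and Hoshi's criterion \cite{Hos} on the full cyclotomic character. Neither is available in a pro-$p$ group.

For isomorphisms, smaller quotients have been treated. Shimizu \cite{Shi23} proved the Neukirch--Uchida theorem for maximal pro-$\Sigma$ quotients when the set $\Sigma$ of prime numbers has positive upper density, and asked whether it holds for every non-empty $\Sigma$. Karshon and Shusterman \cite{KS} treated the pro-$\ell$-by-cyclotomic quotient. To state the best result for a single prime, fix an embedding $\Qb\subseteq\C_p$, and let $\log$ be the $p$-adic logarithm with $\log p=0$. The weak $p$-adic Schanuel conjecture is the following statement.

\medskip\noindent
$(S_p)$\ \ If $x_1,\dots,x_m\in\Qb^\times$ and $\log x_1,\dots,\log x_m$ are linearly independent over $\Q$, then these logarithms are algebraically independent over $\Q$.

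\medskip\noindent
A proof of $(S_p)$ has been announced by OpenAI (see \cite[\S3]{Shi26}). We have not checked it, and like \cite{Shi26} we keep $(S_p)$ as an explicit hypothesis.

\begin{known}[Shimizu \cite{Shi26}]
Assume $(S_p)$. If $\Omega'$ and $\Omega$ are $p$-closed and one of them is not totally real, then every isomorphism $\Gal(\Omega'/K)\simeq\Gal(\Omega/k)$ is induced by a unique field isomorphism.
\end{known}

Shimizu also announces there, without proof, an unconditional version for $G_K(p)$ when $\mu_p\subseteq K$. Our first theorem is the pro-$p$ form of Uchida's conjecture, under the same hypothesis as Theorem B.

\begin{thm}\label{t1}
Assume $(S_p)$. Let $\Omega$ be $p$-closed and not totally real, and let $\Omega'/K$ be an arbitrary Galois extension. Then every open homomorphism $\Gal(\Omega'/K)\to\Gal(\Omega/k)$ is induced by a unique field embedding $\Omega\to\Omega'$.
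\end{thm}

This applies to $\Omega=k(p)$ when $k$ has a complex place, and to $\Omega=k(2)$ for every $k$. Our other two theorems are unconditional, and allow totally real fields.

\begin{thm}\label{t2}
Let $p$ be odd, let $\Omega'$ and $\Omega$ be $p$-closed, and let $\sigma:\Gal(\Omega'/K)\simeq\Gal(\Omega/k)$ be an isomorphism. The following are equivalent.

(a)\ \ $\sigma$ is induced by a unique field isomorphism $\Omega\simeq\Omega'$.

(b)\ \ There are a totally real number field $F\subseteq\Omega$ and a prime $\mathfrak p\mid p$ of $F$ such that $\sigma^{-1}$ maps each decomposition group above $\mathfrak p$ into a decomposition group above $p$.
\end{thm}

Taking $F=\Q$, we see that every number field $k$ is determined by $G_k(p)$ together with its decomposition groups above $p$. Condition (b) is often automatic:

\begin{thm}\label{t3}
Let $p$ be odd. Every isomorphism $\Gal(\Omega'/K)\simeq\Gal(\Omega/k)$ is induced by a unique field isomorphism in each of the following cases.

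(1)\ \ $\Omega'=K(p)$, $\Omega=k(p)$, the field $k$ is totally real, and $\mu_p\subseteq k_{\mathfrak p}$ for some $\mathfrak p\mid p$.

(2)\ \ $\Omega'=K(p)$, $\Omega=k(p)$, and $\mu_p\subseteq k_{\mathfrak p}$ for all $\mathfrak p\mid p$.

(3)\ \ $\Omega'$ and $\Omega$ are both $p$-closed and $\ell$-closed, for some prime $\ell$ dividing $p-1$.
\end{thm}

\begin{rem}
Case (1) includes $p=3$ and $k=\Q(\sqrt d)$ for $d>0$, $d\equiv6\pmod 9$. Case (3) answers Shimizu's question, for all number fields, whenever $\Sigma$ contains primes $\ell$ and $p$ with $\ell\mid p-1$. An example is $\Sigma=\{3,7\}$. For totally real fields and finite sets of odd primes, these statements do not follow from Theorem B even if $(S_p)$ is granted.
\end{rem}

\section{Residue characteristics}

In this section $\sigma:G_K\to G_k(p)$ is a surjective homomorphism, and $k$ is totally imaginary if $p=2$. The letters $u,v,w$ denote primes of $\Qb$. For a number field $M$, let $D_w(M)$ and $I_w(M)$ be the decomposition and inertia groups in $G_M$, and let $\Db_w(M)$ and $\Ib_w(M)$ be their images in $G_M(p)$. We use $u$ on the side of $K$ and $v$ on the side of $k$. Thus $Nu$ and $Nv$ are the norms of $u|_K$ and $v|_k$, and $\Fr_u\in G_K$ and $\Fr_v\in G_k(p)$ are Frobenius elements.

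We say that $u$ is {\it linked} to $v$ if
\[
u\nmid p,\qquad \sigma(I_u(K))\ne1,\qquad\sigma(D_u(K))\subseteq\Db_v(k).
\]
Consider the following condition on $\sigma$.

\medskip\noindent
(R)\ \ There is a finite Galois extension $N_0/\Q$ such that, for all but finitely many prime numbers $q$ splitting completely in $N_0$, every $v\mid q$ has a prime $u\mid q$ linked to it.

\medskip\noindent
Our aim here is to prove (R) in two situations.

\begin{prop}\label{p1}
If $(S_p)$ holds and $k$ has a complex place, then $\sigma$ satisfies (R).
\end{prop}

\begin{prop}\label{p2}
Let $p$ be odd, and suppose that $\sigma$ comes from an isomorphism $G_K(p)\simeq G_k(p)$, also written $\sigma$. Let $F\subseteq k$ be totally real and $\mathfrak p\mid p$ a prime of $F$. Suppose that for each $w\mid\mathfrak p$ there is $w'\mid p$ with $\sigma^{-1}(\Db_w(k))\subseteq\Db_{w'}(K)$. Then $\sigma$ satisfies (R).
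\end{prop}

The use of $(S_p)$ to compare Frobenius elements in $\Z_p$-extensions is due to Shimizu \cite[\S3]{Shi26}, who adapts an idea of Takahashi. His argument starts from a bijection between primes. In Proposition \ref{p1} there is no such bijection, and we count transcendence degrees instead. Proposition \ref{p2} works with Kummer classes, because a totally real field has too few $\Z_p$-extensions. It rests on the Waldschmidt--Masser theorem. According to \cite{Shi26}, so does the announced proof for $\mu_p\subseteq K$.

We need the pro-$p$ form of Neukirch's local theory. A Demu\v skin group is a finitely generated pro-$p$ Poincar\'e duality group of dimension two.

\begin{known}[{see \cite[Lemma 1.1, Proposition 1.3]{Shi26}; $(S_p)$ is not needed}]\label{local}
Let $M$ be a number field.

(1)\ \ $\Db_w(M)$ is the maximal pro-$p$ quotient of $D_w(M)$.

(2)\ \ $\Db_w(M)\cap\Db_{w'}(M)=1$ unless $w$ and $w'$ agree on $M(p)$.

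(3)\ \ Every closed Demu\v skin subgroup of $G_M(p)$ lies in some $\Db_w(M)$.
\end{known}

The local groups are described in \cite[(7.5.9), (7.5.11)]{NSW}. If $w\nmid p$ and $w|_M$ has norm $n$, then $\Db_w(M)$ is unramified and isomorphic to $\Z_p$, unless $n\equiv1\pmod p$. In that case it is the Demu\v skin group $\langle t,f\mid ftf^{-1}=t^n\rangle\simeq\Z_p\rtimes\Z_p$, with inertia group $\langle t\rangle$. If $w\mid p$, then $\Db_w(M)$ is Demu\v skin of rank $[M_w:\Q_p]+2$ when $\mu_p\subseteq M_w$, and free of rank $[M_w:\Q_p]+1$ otherwise. Also, $G_k(p)$ has cohomological dimension at most two, so it is torsion-free.

The next two lemmas are pro-$p$ versions of arguments of Uchida \cite[\S1]{Uch81}.

\begin{lem}\label{link}
Suppose that $u\nmid p$ and $\sigma(I_u(K))\ne1$. Then $u$ is linked to a prime $v\nmid p$, whose restriction to $k(p)$ is unique. We have $Nu\equiv Nv\equiv1\pmod p$ and
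\[
\sigma(I_u(K))\subseteq\Ib_v(k),\qquad
\sigma(\Fr_u)\in\Fr_v^{\,c}\,\Ib_v(k),\qquad c=\frac{\log Nu}{\log Nv}.
\]
\end{lem}

{\bf Proof.}\ \
The restriction of $\sigma$ to $D_u(K)$ factors through $\langle t,f\mid ftf^{-1}=t^{Nu}\rangle$. It is injective on $\langle t\rangle$, because $\sigma(t)\neq1$ and $G_k(p)$ is torsion-free. Its kernel therefore commutes with $t$. Since $\log Nu\ne0$, the centralizer of $t$ is $\langle t\rangle$, so the kernel is trivial.

Hence $\sigma(D_u(K))$ is Demu\v skin of rank two. By Theorem \ref{local} it lies in some $\Db_v(k)$, and $v|_{k(p)}$ is unique. In a decomposition group above $p$, closed subgroups of infinite index are free, and open subgroups are free or of rank at least three. So $v\nmid p$, and $Nv\equiv1\pmod p$ because $\Db_v(k)$ is not abelian.

As $t^{Nu-1}$ is a commutator and $\Db_v(k)/\Ib_v(k)\simeq\Z_p$, we have $\sigma(t)\in\Ib_v(k)$. Write $\sigma(f)\in\Fr_v^c\,\Ib_v(k)$ with $c\in\Z_p$. Conjugating $\sigma(t)$ by $\sigma(f)$ gives $Nu=(Nv)^c$.
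\hfill$\Box$

\medskip
If $u$ is linked to $v$, and $h\in G_k$ lifts $\sigma(g)$, then $gu$ is linked to $hv$. Thus $u|_K$ determines $v|_k$. Since $\sigma$ is surjective, every prime above $v|_k$ has a $G_K$-conjugate of $u$ linked to it.

\begin{lem}\label{cover}
(1)\ \ Let $T$ be a finite set of primes of a number field $M$, all of norm $\equiv1\pmod p$. The characters $G_M\to\F_p$ unramified outside $T$ form a space of dimension at least $\#T-[M:\Q]$.

(2)\ \ Outside a finite set of primes of $k$, every $v$ with $Nv\equiv1\pmod p$ has a prime linked to it.
\end{lem}

{\bf Proof.}\ \
(1) The ray class group of modulus $\prod_{\mathfrak q\in T}\mathfrak q$ contains the quotient of $\prod_{\mathfrak q\in T}(\mathcal O_M/\mathfrak q)^\times$ by the image of $\mathcal O_M^\times$. The group $\mathcal O_M^\times$ is generated by at most $[M:\Q]$ elements.

(2) Let $T$ be a finite set of primes of $k$ of norm $\equiv1\pmod p$, such that nothing is linked to a prime above $T$. If $\psi:G_k(p)\to\F_p$ is unramified outside $T$, then $\psi\circ\sigma$ is unramified at every $u\nmid p$ by Lemma \ref{link}. There are only finitely many such characters of $G_K$, and $\psi\mapsto\psi\circ\sigma$ is injective. So $\#T$ is bounded by (1).
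\hfill$\Box$

\medskip
{\bf Proof of Proposition \ref{p1}.}\ \
Let $M$ be a number field and $\psi:G_M\to\Q_p$ a homomorphism. Then $\psi$ is unramified outside $p$. By class field theory there are $b_\tau\in\C_p$, indexed by the embeddings $\tau:M\to\Qb$, such that
\begin{equation}\label{rec}
\frac{\psi(\Fr_{\mathfrak q})}{\log N\mathfrak q}
=\frac{\sum_\tau b_\tau\log\tau\beta}{\sum_\tau\log\tau\beta}
\end{equation}
whenever $\mathfrak q\nmid p$ and $\beta$ generates a positive power of $\mathfrak q$. Indeed, $\psi$ is a linear form in the logarithms on the local units above $p$, and we apply reciprocity to $\beta$. If all $b_\tau$ are equal, then $\psi$ is a multiple of the logarithm of the cyclotomic character, by the \v Cebotarev density theorem.

Since $k$ has a complex place, $\Hom(G_k(p),\Q_p)$ has dimension at least two \cite[(10.3.20)]{NSW}. So we can fix $\psi$ in this space whose coefficients $b_\tau$ are not all equal. Let $a_\rho$ be the coefficients of $\psi\circ\sigma$, where $\rho$ runs over the embeddings of $K$. Put $n:=[k:\Q]$, and let $N_0$ be the Galois closure of $k(\mu_p)$ over $\Q$.

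Call a prime $\mathfrak v$ of $k$ {\it bad} if its residue characteristic $q$ splits completely in $N_0$, and some $u\nmid q$ is linked to a prime above $\mathfrak v$. By Lemma \ref{cover} (2), it is enough to show that there are only finitely many bad primes.

Suppose not, and take $m>[K:\Q]+n$. Since $u|_K$ determines $v|_k$, we can choose linked pairs $(u_i,v_i)$, $1\le i\le m$, such that each $v_i|_k$ is bad and the $2m$ residue characteristics are distinct. Let $\alpha_i\in K$ and $\beta_i\in k$ generate positive powers of $u_i|_K$ and $v_i|_k$. Let $E$ be the field generated over $\Q$ by all the $\log\rho\alpha_i$.

The residue characteristic of $v_i$ splits completely in $N_0$. So the $mn$ numbers $\tau\beta_i$ have non-empty and pairwise disjoint supports, which also avoid the supports of the $\rho\alpha_j$. A unit of $\C_p$ with logarithm zero is a root of unity. Hence the $\log\tau\beta_i$ are linearly independent over $\Q$ modulo the span of the $\log\rho\alpha_j$. By $(S_p)$, they are algebraically independent over $E$.

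On the other hand, Lemma \ref{link} gives
\[
\lambda_i:=\frac{\psi(\sigma(\Fr_{u_i}))}{\log Nu_i}=\frac{\psi(\Fr_{v_i})}{\log Nv_i}.
\]
Applying \eqref{rec} to the left side shows that $\lambda_i$ lies in the field $E'$ generated over $E$ by all $a_\rho$ and $b_\tau$. Applying it to the right side gives
\[
\sum_\tau(b_\tau-\lambda_i)\log\tau\beta_i=0 .
\]
For each $i$ this is a non-trivial linear relation over $E'$. So the $\log\tau\beta_i$ generate an extension of $E$ of transcendence degree at most
\[
[K:\Q]+n+m(n-1)<mn,
\]
a contradiction.
\hfill$\Box$

\medskip
For Proposition \ref{p2} we use the following theorem in place of $(S_p)$. Let $\mathcal U\subseteq\Qb^\times$ be the group of elements of absolute value one in $\C_p$.

\begin{known}[{Waldschmidt \cite{Wal}, Masser \cite{Mas}; see \cite[\S5]{Das}}]\label{WM}
Let $A$ be an $m\times n$ matrix with entries in $\log\mathcal U$, of rank less than $mn/(m+n)$. Then there are $P\in\mathrm{GL}_m(\Q)$ and $Q\in\mathrm{GL}_n(\Q)$ such that $PAQ$ has a zero block of size $m'\times n'$ with $m'/m+n'/n>1$.
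\end{known}

The next lemma is a weak form of a result of Emsalem \cite{Ems}.

\begin{lem}\label{ker}
Let $R\subseteq\C_p$ be a $\Q$-subspace of finite dimension $n\ge1$. The kernel of the map $R\otimes_\Z\mathcal U\to\C_p$, $a\otimes x\mapsto a\log x$, has dimension at most $n!$ over $\Q$.
\end{lem}

{\bf Proof.}\ \
The logarithm is injective on $\Q\otimes\mathcal U$, which settles the case $n=1$. Let $n>1$, and suppose that the kernel contains $m>n!$ independent elements. A basis of $R$ turns them into the rows of an $m\times n$ matrix of logarithms, of rank at most $n-1<mn/(m+n)$. Apply Theorem \ref{WM}. We have $n'\ge1$, and $n'<n$ because the rows are independent over $\Q$. Hence $m'>m/n>(n-1)!$. The rows of the zero block give $m'$ independent elements of the kernel for a subspace of $R$ of dimension $n-n'$. This is impossible by induction.
\hfill$\Box$

\medskip
{\bf Proof of Proposition \ref{p2}.}\ \
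Let $\chi$ be the $p$-adic cyclotomic character and $\omega$ its Teichm\"uller part. The character $\theta:=\chi\omega^{-1}$ factors through $G_K(p)$ and $G_k(p)$.

Apply Lemma \ref{link} to $\sigma$ and to $\sigma^{-1}$. It shows that linking is a bijection between the primes of $K(p)$ with $Nu\equiv1\pmod p$ and the primes of $k(p)$ with $Nv\equiv1\pmod p$, which matches decomposition groups and inertia groups. For a linked pair we have $\theta(\sigma(\Fr_u))=(Nv)^c=Nu=\theta(\Fr_u)$. By the \v Cebotarev density theorem over $K(\mu_p)$, it follows that $\theta\circ\sigma=\theta$.

\smallskip
{\it Step 1: Kummer theory.}
Put $C:=\Q_p(\mu_p)\subseteq\C_p$ and $U:=C\otimes_\Z\Qb^\times$, written additively. The group $G_\Q$ acts on the second factor. Extend $\log$ and the valuations $\ord_w$ linearly to $U$, where $\ord_w$ takes the value $1$ on the residue characteristic of $w$. For a character $\lambda:G_M\to\mu_{p(p-1)}\subseteq C^\times$, let $M_\lambda/M$ be the extension cut out by $\lambda$, and put
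\[
U(\lambda):=\{y\in U\mid gy=\lambda(g)y\ \text{ for all }g\in G_M\}\subseteq C\otimes M_\lambda^\times .
\]
Kummer theory over $M_\lambda$ gives an isomorphism $\delta$ from $U(\lambda)$ onto the space of classes in $H^1(G_M,C(\chi\lambda^{-1}))$ that are ramified at only finitely many primes of $M$. For $w\nmid p$, the restriction of $\delta(y)$ to a small open subgroup of $I_w(M)$ is $\ord_w(y)\,t_w$. Here $t_w$ is the Kummer character of the residue characteristic, a non-zero tame character with values in $\Z_p$.

Let $\eta:G_k(p)\to\mu_p$ be a character and $\eta':=\eta\circ\sigma$. For $\lambda=\omega\eta$ we have $\chi\lambda^{-1}=\theta\eta^{-1}$. This character factors through $G_k(p)$, so inflation identifies the groups $H^1$ for $G_k(p)$ and $G_k$. The same holds for $\eta'$ and $K$. Since $\theta\circ\sigma=\theta$, we obtain an isomorphism
\[
\sigma_*:U(\omega\eta')\simeq U(\omega\eta).
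\]
If $u$ is linked to $v$, define $e=e(u,v)\in\Q_p^\times$ by $t_u=e\,(t_v\circ\sigma)$. It does not depend on $\eta$, and
\begin{equation}\label{ord}
\ord_v(\sigma_*y)=e\cdot\ord_u(y).
\end{equation}
If $v\nmid p$ and $Nv\not\equiv1\pmod p$, then $\Ib_v(k)=1$, and so $\ord_v(\sigma_*y)=0$.

\smallskip
{\it Step 2: a family of Kummer classes.}
Let $N_0$ be the Galois closure of $k(\mu_p)$ over $\Q$, and let $q$ split completely in $N_0$. Fix $v\mid q$ and a prime $u$ linked to it. We shall prove that $u\mid q$, which gives (R).

Let $X$ be the set of characters $\eta:G_F\to\mu_p$ that are trivial on $D_v(F)$ and non-trivial on $D_w(F)$ for all $w\mid p$. By the Grunwald--Wang theorem $X$ is infinite, since we may also prescribe ramification at any further prime of norm $\equiv1\pmod p$. For $\eta\in X$, define $\eta'$ from the restriction of $\eta$ to $G_k$. Then $\eta'$ is trivial on $D_u(K)$.

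Suppose that a character $\lambda:G_M\to\mu_{p(p-1)}$ is trivial on $D_w(M)$. Choose $\beta\in\Q\otimes M_\lambda^\times$ supported at the single prime $w|_{M_\lambda}$, with $\ord_w(\beta)=1$. Then
\[
\sum_{g\in\Gal(M_\lambda/M)}\lambda(g)^{-1}\otimes g\beta\ \in\ U(\lambda)
\]
is supported above $w|_M$, has $\ord_w=1$, and has coefficients in $\Q(\mu_{p(p-1)})$. Let $y_\eta$ be this element for $(M,\lambda,w)=(K,\omega\eta',u)$, and let $z_\eta$ be this element for $(F,\omega\eta,v)$.

Let $g_1,\dots,g_r$ represent $G_F/G_k$. We claim that
\begin{equation}\label{norm}
\sum_{i=1}^r(\omega\eta)(g_i)^{-1}\,g_i(\sigma_*y_\eta)=e\,z_\eta .
\end{equation}
Call the left side $z$. It is an eigenvector of $G_F$ with character $\lambda=\omega\eta$. By Step 1, $\sigma_*y_\eta$ is supported above $v|_k$ and $p$, so $z$ is supported above $v|_F$ and $p$. For $w\mid p$ and $g\in D_w(F)$ we have $\ord_w(z)=\ord_w(gz)=\lambda(g)\,\ord_w(z)$. As $\lambda$ is non-trivial on $D_w(F)$, this forces $\ord_w(z)=0$. Since $q$ splits completely in $k$, the prime $g_i^{-1}v$ lies above $v|_k$ only when $g_i\in G_k$. So $\ord_v(z)=e$ by \eqref{ord}.

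Thus all valuations of $z-ez_\eta$ vanish, and this element lies in $C\otimes\mathcal O_{F_\lambda}^\times$. Now $F$ is totally real, and $\lambda$ takes the value $-1$ at every complex conjugation. Hence $F_\lambda$ is a CM field. Complex conjugation acts trivially on $C\otimes\mathcal O_{F_\lambda}^\times$, and acts by $-1$ on $z-ez_\eta$. This proves \eqref{norm}.

\smallskip
{\it Step 3: a linear relation independent of $\eta$.}
We may choose the embedding $\Qb\subseteq\C_p$ so that the prime $w_0$ it defines lies above $\mathfrak p$. Put $w_i:=g_i^{-1}w_0$. By hypothesis there are $w_i'\mid p$ with $\sigma^{-1}(\Db_{w_i}(k))\subseteq\Db_{w_i'}(K)$.

A $p$-adic field has only finitely many characters of order $p$. After replacing $X$ by an infinite subset, we may therefore assume that the values $\eta(g_i)$, and the restrictions of $\eta'$ to the groups $D_{w_i'}(K)$, do not depend on $\eta\in X$. Then neither do the restrictions of $\eta$ to the groups $D_{w_i}(k)$.

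Let $y\in U(\omega\eta')$. By local Kummer theory, $\log(g_i\sigma_*y)$ is a linear function of the restriction of $\delta(\sigma_*y)$ to $\Db_{w_i}(k)$. That restriction is the pull-back under $\sigma^{-1}$ of the restriction of $\delta(y)$ to $\Db_{w_i'}(K)$. Both operations involve only the local characters just fixed. So $\log(g_i\sigma_*y)$ is the value at $\delta(y)$ of a $C$-linear map
\[
H^1(D_{w_i'}(K),C(\theta\eta'^{-1}))\longrightarrow\C_p
\]
that does not depend on $\eta$.

Let $\mathcal M$ be the extension of $K_{w_i'}$ cut out by $\omega\eta'$. The source of this map is a subspace of $C\otimes_{\Z_p}\widehat{\mathcal M^\times}$, where the hat denotes pro-$p$ completion. Every $C$-linear map from the latter space to $\C_p$ is a $\C_p$-linear combination of the valuation and the maps $\log\circ s$, for the $\Q_p$-embeddings $s:\mathcal M\to\C_p$. On algebraic numbers, each $s$ agrees with an element of $G_\Q$. Moreover $y_\eta$ has valuation zero above $p$. Taking the logarithm of \eqref{norm}, we therefore find $a_1,\dots,a_n\in\C_p$ and $\tau_1,\dots,\tau_n\in G_\Q$ such that
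\begin{equation}\label{rel}
e\log z_\eta=\sum_{j=1}^na_j\log(\tau_jy_\eta)\qquad\text{for all }\eta\in X.
\end{equation}

\smallskip
{\it Step 4: conclusion.}
Let $R\subseteq\C_p$ be the $\Q(\mu_{p(p-1)})$-span of $e,a_1,\dots,a_n$. The elements
\[
Y_\eta:=e\,z_\eta-\sum_ja_j\,\tau_jy_\eta\qquad(\eta\in X)
\]
lie in $R\otimes\mathcal U$, and \eqref{rel} says that they belong to the kernel in Lemma \ref{ker}. Since $X$ is infinite, there is a non-trivial finite relation $\sum r_\eta Y_\eta=0$ with $r_\eta\in\Q$.

Suppose that $u\nmid q$. Then the $\tau_jy_\eta$ have valuation zero at all primes above $q$. Applying $\ord_{h^{-1}v}$ for $h\in G_F$, we get
\[
e\sum r_\eta\,(\omega\eta)(h)=0\qquad\text{for all }h\in G_F.
\]
This contradicts the linear independence of characters. Hence $u\mid q$.
\hfill$\Box$

\section{Construction of field embeddings}

We now pass from (R) to an embedding of fields. No transcendence is used in this section.

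\begin{prop}\label{p3}
(1)\ \ A homomorphism $\sigma:G_K\to G_k(p)$ is induced by at most one embedding $k(p)\to\Qb$.

(2)\ \ If $\sigma$ is as in Section 2 and satisfies (R), then it is induced by an embedding.
\end{prop}

As in Uchida's method \cite{Uch76,Uch79}, elements of a Galois group will be identified by their action on characters of order $p$. Let $\pi:G_k\to G_k(p)$ be the projection. Let $L/k$ be a finite Galois subextension of $k(p)/k$, and let $N/\Q$ be a finite Galois extension containing $KL(\mu_p)$. Put
\[
\Delta:=\Gal(N/\Q),\qquad A:=\Hom(G_N,\F_p),\qquad B:=\Hom(\Gal(k(p)/L),\F_p).
\]
Since $k(p)=L(p)$, we have $B=\Hom(G_L,\F_p)$. The group $\Delta$ acts on $A$ by $(\tau\phi)(x)=\phi(\tau^{-1}x\tau)$, and $\Gal(L/k)$ acts on $B$ in the same way. Define $a:B\to A$ by $a(\psi):=\psi\circ\pi|_{G_N}$. Then $a(h\psi)=h\,a(\psi)$ for $h\in G_k$.

\begin{lem}\label{stab}
Every subgroup $B_1\subseteq B$ of finite index contains an element $\psi$ such that the stabilizer of $a(\psi)$ in $\Delta$ is $\Gal(N/L)$.
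\end{lem}

{\bf Proof.}\ \
Let $T$ be a finite set of primes of $L$, lying above distinct prime numbers that split completely in $N$. If $T$ is large, Lemma \ref{cover} (1) gives $\psi\in B_1$ that is unramified outside $T$ and ramified at some $\mathfrak q\in T$. Let $q$ be the residue characteristic of $\mathfrak q$. The primes of $N$ above $q$ at which $a(\psi)$ ramifies are exactly those above $\mathfrak q$, and they form one orbit of $\Gal(N/L)$. Since $\Delta$ acts simply transitively on the primes above $q$, the stabilizer of this orbit is $\Gal(N/L)$. Conversely, $\Gal(N/L)$ fixes $a(\psi)$.
\hfill$\Box$

\medskip
{\bf Proof of Proposition \ref{p3}.}\ \
(1) Suppose that two embeddings induce $\sigma$, and extend them to $\tau,\tau'\in G_\Q$. For $x\in G_N$ we have $\pi(\tau^{-1}x\tau)=\sigma(x)=\pi(\tau'^{-1}x\tau')$. Hence $\tau a(\psi)=\tau'a(\psi)$ for all $\psi\in B$, and Lemma \ref{stab} gives $\tau|_L=\tau'|_L$. As $L$ is arbitrary, the two embeddings agree.

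(2) Let $\sigma_L:G_K\to\Gal(L/k)$ be the map given by $\sigma$. Enlarge $N$ so that it contains $N_0$ and $\sigma_L(G_N)=1$. Define $b:B\to A$ by $b(\psi):=\psi\circ\sigma|_{G_N}$. Then $b(\sigma_L(g)\psi)=g\,b(\psi)$ for $g\in G_K$. For $\tau\in\Delta$, consider the closed subgroup
\[
H_\tau:=\{x\in G_N\mid(\tau^{-1}b(\psi))(x)=a(\psi)(x)\ \text{ for all }\psi\in B\}.
\]

We claim that $G_N=\bigcup_{\tau\in\Delta}H_\tau$. Suppose that $x$ lies in no $H_\tau$. For each $\tau$, choose $\psi_\tau\in B$ such that $\phi_\tau:=\tau^{-1}b(\psi_\tau)-a(\psi_\tau)$ does not vanish at $x$. By the \v Cebotarev density theorem, there are infinitely many prime numbers $q$ splitting completely in $N$ with the following property: some $v\mid q$ has a Frobenius element $x'\in G_N$ with $\phi_\tau(x')=\phi_\tau(x)$ for all $\tau$. Take such a $q$ at which all $\psi_\tau$ are unramified and which is not an exception in (R).

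There is a prime $u\mid q$ linked to $v$. Write $u=\tau v$ with $\tau\in G_\Q$, and denote the image of $\tau$ in $\Delta$ by the same letter. Then $\tau x'\tau^{-1}$ is a Frobenius element at $u$. Since $Nu=Nv=q$, Lemma \ref{link} gives
\[
\sigma(\tau x'\tau^{-1})\in\pi(x')\,\Ib_v(k).
\]
Applying $\psi_\tau$ yields $\phi_\tau(x')=0$. This contradiction proves the claim.

A finite union of closed sets with empty interior has empty interior. So some $H_\tau$ is open in $G_N$; fix this $\tau$. The linear map $\tau^{-1}b-a$ takes its values among the characters trivial on $H_\tau$, so its image is finite. Hence $b=\tau a$ on a subgroup $B_1\subseteq B$ of finite index. Intersecting $B_1$ with its conjugates, we may assume that it is stable under $\Gal(L/k)$.

Choose $\psi\in B_1$ as in Lemma \ref{stab}. Let $g\in G_K$, and let $h\in G_k$ lift $\sigma_L(g)$. Then
\[
g\tau\,a(\psi)=g\,b(\psi)=b(h\psi)=\tau\,a(h\psi)=\tau h\,a(\psi).
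\]
Therefore $g\tau$ and $\tau h$ agree on $L$. In other words, $\tau|_L$ induces $\sigma_L$.

Thus for each $L$ the finite set of embeddings $L\to\Qb$ inducing $\sigma_L$ is non-empty. These sets form a projective system under restriction. Any element of the limit is an embedding $k(p)\to\Qb$ inducing $\sigma$.
\hfill$\Box$

\section{Proofs of Theorems 1, 2 and 3}

Let $\Omega$ be $p$-closed and let $\sigma:\Gal(\Omega'/K)\to\Gal(\Omega/k)$ be open. We regard $\sigma$ as a homomorphism on $G_K$. Let $L/k$ be a finite Galois subextension of $\Omega/k$, so large that $\Gal(\Omega/L)$ lies in the image of $\sigma$. Define $L'\subseteq\Omega'$ by $G_{L'}=\sigma^{-1}(\Gal(\Omega/L))$. Since $\Omega$ is $p$-closed, it contains $L(p)$, and we obtain a surjection
\[
\sigma^L:G_{L'}\longrightarrow G_L(p).
\]

\begin{lem}\label{glue}
If $\sigma^L$ is induced by an embedding $j_L:L(p)\to\Qb$ for all sufficiently large $L$, then $\sigma$ is induced by a unique embedding $j:\Omega\to\Omega'$.
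\end{lem}

{\bf Proof.}\ \
The extension $L(p)/k$ is Galois. For $g\in G_K$, the embedding $g\circ j_L\circ\sigma(g)^{-1}$ also induces $\sigma^L$, so it equals $j_L$ by Proposition \ref{p3} (1). If $L\subseteq M$, then $j_L$ and $j_M|_{L(p)}$ both induce the restriction of $\sigma^L$ to $G_{M'}$, so they agree for the same reason. Hence the $j_L$ glue to an embedding $j$ with $g\circ j=j\circ\sigma(g)$ for all $g\in G_K$. Its image is fixed by $\Gal(\Qb/\Omega')$, and so lies in $\Omega'$. Any embedding inducing $\sigma$ restricts to $j_L$ on $L(p)$, which gives the uniqueness.
\hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{t1}.}\ \
Every sufficiently large $L$ has a complex place, and contains $\sqrt{-1}$ if $p=2$. By Propositions \ref{p1} and \ref{p3}, $\sigma^L$ is induced by an embedding. Now apply Lemma \ref{glue}.
\hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{t2}.}\ \
Clearly (a) implies (b). Assume (b), and let $L\supseteq F$. As $\Omega'$ is also $p$-closed, $\sigma^L$ comes from an isomorphism $G_{L'}(p)\simeq G_L(p)$, and this isomorphism satisfies the hypothesis of Proposition \ref{p2}. By Proposition \ref{p3} and Lemma \ref{glue}, $\sigma$ is induced by a unique embedding $j$.

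It remains to show that $j$ is onto. Take a prime $\mathfrak v$ of $L$ whose residue characteristic splits completely in $L'(\mu_p)$. It has $[L':j(L)]$ prime divisors in $L'$ via $j$, and under $\sigma^L$ all of them are linked to $\mathfrak v$. We saw in the proof of Proposition \ref{p2} that linking is an equivariant bijection, so there is only one. Thus $j(L)=L'$ for all large $L$, and $j(\Omega)=\Omega'$.
\hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{t3}.}\ \
We verify (b). Every pro-$p$ subquotient of a decomposition group at a prime not above $p$ is generated by two elements. On the other hand, for $w\mid p$ the open subgroups of $\Db_w(k)$ have unbounded rank. So it suffices to show, for $w\mid\mathfrak p$, that $\sigma^{-1}$ maps the decomposition group of $w$ into {\it some} decomposition group. The latter then lies above $p$.

In case (1) take $F=k$ and the given $\mathfrak p$. In case (2) take $F=\Q$. In both cases $\Db_w(k)$ is Demu\v skin for $w\mid\mathfrak p$, and we apply Theorem \ref{local} (3) to its preimage.

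In case (3) take $F=\Q$, and let $w\mid p$. Let $L$ be large, with $\sqrt{-1}\in L\cap L'$ if $\ell=2$. Then $\sigma$ gives an isomorphism $G_{L'}(\ell)\simeq G_L(\ell)$. The norm of $w|_L$ is $\equiv1\pmod\ell$, so $w$ has non-trivial inertia group in $G_L(\ell)$. Apply Lemma \ref{link}, with $\ell$ in place of $p$, to the inverse isomorphism. We obtain a unique prime $w'_L$ of $L'(\ell)$ whose decomposition group contains the preimage of the decomposition group of $w$ in $G_L(\ell)$.

For $L\subseteq M$, the decomposition group of $w$ in $G_M(\ell)$ has non-trivial image in $G_L(\ell)$. By Theorem \ref{local} (2), $w'_M$ therefore restricts to $w'_L$. So the $w'_L$ define a prime $w'$ of $\Omega'$. If $g\in\Gal(\Omega/k)$ fixes $w|_\Omega$, then $\sigma^{-1}(g)w'_L$ has the property that characterizes $w'_L$. Hence $\sigma^{-1}(g)$ fixes $w'$, as required.
\hfill$\Box$

\section{Remarks}

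1.\ \ Assume $(S_p)$, and let $p=2$ or let $k$ have a complex place. Theorem \ref{t1} shows that $k$ embeds in $K$ if and only if there is an open homomorphism $G_K(p)\to G_k(p)$. It also shows that every surjective endomorphism of $G_k(p)$ is an automorphism. Finally, every Galois extension of a number field $K$ with group $G_k(p)$ has the form $K\cdot j(k(p))$ for an embedding $j$ with $j(k)\subseteq K$.

\medskip
2.\ \ The hypothesis $(S_p)$ enters only in Proposition \ref{p1}. We do not know how to replace it there by Theorem \ref{WM}. An open homomorphism is not known in advance to respect the decomposition groups above $p$, so Step 3 in the proof of Proposition \ref{p2} has no counterpart.

\medskip
3.\ \ Two cases are not settled here, even under $(S_p)$. The first is that of open homomorphisms when $\Omega$ is totally real. The second is the Neukirch--Uchida theorem for $G_k(p)$ when $p$ is odd, $k$ is totally real, and no completion of $k$ above $p$ contains $\mu_p$. An example is $k=\Q$. In the second case the decomposition groups above $p$ are free pro-$p$ groups, and by Theorem \ref{t2} the problem is equivalent to showing that isomorphisms respect them.

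\end{document}
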